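\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\tz}{\tilde{z}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
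\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}

\title{The Mumford--Tate conjecture on exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an adjoint Shimura datum $(G,X)$ with no factor of abelian type, and a Hodge generic point of its Shimura variety over a number field. We prove that for every prime $\ell$ the $\ell$-adic monodromy group of the point surjects onto each absolutely simple factor of $G$, and that it is independent of $\ell$. Under a primitivity condition on $X$, automatic when $G$ is absolutely simple, the Galois image is open in $G(\QQ_\ell)$. In particular, the Mumford--Tate conjecture holds at all Hodge generic points of the Shimura varieties attached to $\QQ$-forms of $E_6$ and $E_7$.
\end{abstract}
\maketitle

\section{Introduction}

Fix a Shimura datum $(G,X)$ with $G$ adjoint, and write $\Sh=\varprojlim_K\Sh_K$ for its tower of canonical models. Let $\tx=[h,a]\in\Sh(\ol{\QQ})$. For neat $K$, the image of $\tx$ in $\Sh_K$ is rational over some number field $L$, and the rule $\sigma(\tx)=\tx\rho(\sigma)$ defines a homomorphism $\rho$ from $\Gamma_L=\Gal(\ol{\QQ}/L)$ to $K$. Its components
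\[
\rho_\ell\colon\Gamma_L\to G(\QQ_\ell)
\]
are the specializations of the canonical $\ell$-adic local systems. Let $G_\ell$ be the identity component of the Zariski closure of $\rho_\ell(\Gamma_L)$. If $\Sh_K$ is a moduli space of motives, as Deligne expected (\cite{del79}), then the Mumford--Tate conjecture identifies $G_\ell$ with the Mumford--Tate group of $h$. This prediction makes sense without the motives (see \cite{uy}). Its abelian part is governed by the reciprocity law for tori, and after replacing $G$ by the adjoint group of the Mumford--Tate group the rest becomes:
\begin{itemize}
\item[(MT)] If $\tx$ is \emph{Hodge generic}, that is, if $h$ factors through no proper $\QQ$-subgroup of $G$, then $G_\ell=G_{\QQ_\ell}$ for all $\ell$.
\end{itemize}
For the modular curve this is Serre's $\ell$-adic open image theorem (\cite{ser68}). In abelian type it is a form of the Mumford--Tate conjecture for abelian varieties, of which many cases are known (\cite{pink}, \cite{vasiu}); the proofs depend on Faltings' theorems (\cite{fal}). Call $(G,X)$ \emph{exceptional} if none of its $\QQ$-simple factors is of abelian type. The factors then have type $E_6$, $E_7$, trialitarian $D_4$, or mixed $D_n$. For these data it has only recently been shown that the $\rho_\ell$ form a compatible system (\cite{kp}, \cite{hkkp}, \cite{pat}). Huryn and Zhang (\cite{hz}) combined this with Hilbert irreducibility to transport Zariski density from finitely many $\ell$ to a set of $\ell$ of density one. That method produces points with large Galois image, but it does not apply to a prescribed point.

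In this paper we treat every Hodge generic point and every $\ell$. Let $\mc{D}$ be the Dynkin diagram of $G_{\ol{\QQ}}$, with its Galois action. The Hodge cocharacter $\mu$ marks one \emph{special} node on each component belonging to a non-compact factor of $G_\RR$. A \emph{folding} of $(G,X)$ is a Galois-equivariant surjection of Dynkin diagrams $\mc{D}\to\mc{D}_0$ that maps each component isomorphically onto a component, and for which the set of special nodes is a union of fibers. By analogy with CM types, we say that $(G,X)$ is \emph{primitive} if every folding is an isomorphism.

\begin{thm}\label{mainthm}
Let $(G,X)$ be exceptional, and let $\tx\in\Sh(\ol{\QQ})$ be Hodge generic. Then for every prime $\ell$:
\begin{enumerate}
\item $G_\ell$ is semisimple and surjects, over $\ol{\QQ}_\ell$, onto every simple factor of $G$.
\item $G_\ell$ is conjugate over $\ol{\QQ}_\ell$ to a subgroup of $G_{\ol{\QQ}}$ that does not depend on $\ell$.
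\item If $(G,X)$ is primitive, then $G_\ell=G_{\QQ_\ell}$, and $\rho_\ell(\Gamma_L)$ is open in $G(\QQ_\ell)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{simplecor}
Let $(G,X)$ be exceptional, with $G=\Res_{F/\QQ}H$ and $H$ absolutely simple. Assume that the number of real places at which $H$ is non-compact is prime to $[F:\QQ]$. Then \textup{(MT)} holds for $(G,X)$. In particular, it holds whenever $G$ is a $\QQ$-form of $E_6$ or $E_7$.
\end{cor}

There is moreover no interaction between exceptional factors and factors of abelian type:

\begin{cor}\label{productcor}
Let $(G,X)$ be any adjoint Shimura datum, written as the product of a datum of abelian type and an exceptional datum, and let $\tx$ be Hodge generic. Then $G_\ell$ is the product of its two projections. If the exceptional factor is primitive, then \textup{(MT)} holds at $\tx$ if and only if it holds at the image of $\tx$ in the factor of abelian type.
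\end{cor}

Most of the work goes into the following statement, which holds for all adjoint data.

\begin{thm}\label{centerintro}
Let $\tx$ be Hodge generic, and let $M$ be the image of $G_\ell$ in a simple factor of $G_{\ol{\QQ}_\ell}$. Then $M$ lies in no proper parabolic subgroup, and the center of $M$ is trivial.
\end{thm}

The first assertion follows from a version of Faltings' height argument. The second is needed to rule out subgroups such as $A_7\subset E_7$, and the height argument does not see it, since a finite centralizer does not produce infinitely many Galois-stable lattices. For an abelian variety one gets around this by passing to its square, an operation with no counterpart for $E_7$. We use instead a transcendence argument. If $M$ has a center, then a large Galois-stable part of the Hecke orbit of $\tx$ reduces, at one well-chosen place, into a fixed neighborhood of a proper special subvariety. This remains true in a tower of \'etale covers in which the special subvariety has bounded degree. Siegel's lemma and the product formula then place that part of the Hecke orbit on hypersurfaces of impossibly small degree.

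Here is the plan of the paper, together with the sources of the ideas it borrows. In \S\ref{recsection} we state the results we use on canonical local systems and integral models. In \S\ref{irrsection} we prove the first half of Theorem \ref{centerintro}. The method is that of Tate and Faltings, with heights defined by $\ell$-adic Hodge theory as in \cite{kato}, \cite{kos}, \cite{pst}; for finiteness results over function fields see \cite{bst2}. In \S\ref{torisection} we adapt Serre's Frobenius tori (\cite{ser81}) and Pink's weak Hodge cocharacters (\cite{pink}). In \S\ref{specialsection} we join a reduction of $\tx$ to the reduction of a special point by a chain of complete curves. The known CM lifting theorems (\cite{bst}, \cite{my}) concern $\mu$-ordinary points, and $\tx$ is not known to have any $\mu$-ordinary reduction, so we prove what we need, starting from the strategy of \cite{kisin} and \cite{kmps}. (General CM lifting results of Lee and Madapusi are announced in \cite{my}; we do not use them.) In \S\ref{heckesection} we prove a zero estimate for Hecke orbits, combining the descending induction of \cite{phil} with a monodromy argument of the kind used in \cite{ky}. The transcendence argument occupies \S\ref{centersection}. \'Etale covers are used to sharpen Diophantine inequalities in \cite{cz} and \cite{mr}, and Xie and Yang (\cite{xy}) have recently transferred Tate's theorem from finite fields to number fields by a different route, through equidistribution of torsion points. In \S\ref{excsection} we deduce Theorem \ref{mainthm} by Lie theory.

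Two questions are left open. First, when $(G,X)$ is imprimitive, our proof shows that $G_\ell$ is the diagonal subgroup attached to some folding, but it does not exclude a non-trivial folding. For $G=G_1\times G_1$, doing so would amount to an analogue of Faltings' isogeny theorem. Second, we prove openness one prime at a time, and we do not prove adelic openness.

\section{Recollection on canonical local systems}\label{recsection}

From now on $G$ is adjoint, $\tx$ is Hodge generic, and $K=\prod K_\ell$ is neat. The image of $\tx$ in any $\QQ$-factor is again Hodge generic. Enlarging $L$ does not change $G_\ell$, and we do so freely. Sign conventions for Hodge and Newton cocharacters play no role. Our starting point is the compatibility theorem.

\begin{thm}[{\cite[Theorem 1.1, Corollary 1.2]{pat}, \cite{kp}, \cite{hkkp}}]\label{compat}
After a finite extension of the reflex field, $\Sh_K$ has a smooth model $\mc{S}$ away from finitely many primes, such that for all $\ell$ the canonical $\ell$-adic local system extends to $\mc{S}[1/\ell]$. At a closed point of residue characteristic $p$, the semisimple conjugacy class of Frobenius is $\QQ$-rational and independent of $\ell\neq p$. The $p$-adic local system is crystalline, and the linearized crystalline Frobenius defines the same class.
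\end{thm}

The geometric monodromy on the special fibers of $\mc{S}$ is Zariski dense in $G$, by tame specialization. Lafforgue's theorem (\cite[\S VII.2]{laf}, \cite{del12}) therefore shows that the adjoint local system is pure of weight zero, and that its Frobenius eigenvalues in characteristic $p$ are units away from $p$.

Now let $p$ be large, so that $K=K_pK^p$ with $K_p=\mc{G}(\ZZ_p)$ hyperspecial. Put $\FF=\ol{\FF}_p$. By a \emph{crystal} over a perfect $\FF$-algebra $R$ we mean a $\mc{G}$-torsor over $W(R)$ with a Frobenius isogeny of type $\mu$. For $b\in B(G,\mu)$, let $J_b$ be the automorphism group of the isocrystal, and let $\mc{M}$ be the integral local Shimura variety of \cite{sw}. Its reduced locus is the affine Deligne--Lusztig variety $X_\mu(b)$, whose points $c$ classify crystals $\mc{P}_c$ in the isocrystal $b$.

\begin{thm}[\cite{bst}, \cite{my}, \cite{ito}]\label{serretate}
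For all sufficiently large $p$, the following hold over each place above $p$.
\begin{enumerate}
\item $\Sh_{K_p}$ extends to a pro-\'etale $K^p$-torsor $\mc{S}_\infty\to\mc{S}$, and the action of $G(\Af^p)$ extends to $\mc{S}_\infty$.
\item $\mc{S}_\infty$ carries a $G(\Af^p)$-equivariant $\mc{G}$-shtuka, pulled back from $\mc{S}$ and extending the $p$-adic local system. In particular, a point $y$ with values in a perfect $\FF$-algebra has a crystal $\mc{P}_y$.
\item For $y\in\mc{S}_\infty(\FF)$ and $c\in X_\mu(b)(\FF)$, an isomorphism $\mc{P}_y\cong\mc{P}_c$ functorially induces an isomorphism of $v$-sheaves between the formal completions of $\mc{S}_\infty$ at $y$ and of $\mc{M}$ at $c$, compatible with the shtukas.
\end{enumerate}
\end{thm}

Indeed, \cite[\S1.1]{my} provides a formally \'etale map from the completion of $\mc{S}$ to the stack of prismatic $\mc{G}$-$F$-gauges of type $\mu$, which is Hecke-equivariant by the full faithfulness theorem of \cite[\S1.5]{my}. So the first formal completion in (3) is the universal deformation space of $\mc{P}_y$. The second is that of $\mc{P}_c$, by \cite[\S5]{ito}.

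Finally we need the Hodge--Tate filtration, at an arbitrary prime. The next statement applies to every adjoint datum and every neat level.

\begin{thm}[{\cite{dllz}, \cite[\S2.2, \S4]{rc}}]\label{hodgetate}
Fix $\ol{\QQ}\to\CC_\ell$. The canonical $\ell$-adic local system is de Rham, with Hodge cocharacter in the class of $\mu^{\pm1}$. On a smooth toroidal compactification, the Hodge--Tate filtration of the adjoint local system $\mf{g}$ gives a surjection
\[
\theta\colon\mf{g}\otimes\widehat{\mc{O}}\to\Omega^1(\log)\otimes\widehat{\mc{O}}(-1)
\]
of pro-Kummer-\'etale sheaves, which is Hecke-equivariant over the interior. At an algebraic point, $\theta$ is the projection to the summand of Hodge--Tate weight $1$.
\end{thm}

\section{Irreducibility}\label{irrsection}

In this section, and in \S\S\ref{heckesection}--\ref{centersection}, we take $G=\Res_{F/\QQ}H$ with $F$ totally real and $H$ absolutely simple. Let $F'/F$ be a finite totally real extension, and let $\lambda\mid\ell$ be a place of $F'$. The group $G'=\Res_{F'/\QQ}H_{F'}$ belongs to a Shimura datum $(G',X')\supset(G,X)$, and we view $\tx$ as a point of its tower. Let $d=\dim X'$.

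Choose a pro-$\ell$ compact open subgroup $U_0\subset H(F'_\lambda)$. Choose a level $K^\lambda$ away from $\lambda$ such that $K^\lambda U$ is neat for every compact open $U\subset H(F'_\lambda)$. Enlarge $L$ so that $\rho(\Gamma_L)\subset K^\lambda U_0$, and let $\rho_\lambda$ be the component of $\rho$ at $\lambda$. Write $S_U=\Sh_{K^\lambda U}(G',X')_L$, and let $x\in S_{U_0}(L)$ be the image of $\tx$. The Mumford--Tate group $G$ of $\tx$ has trivial centralizer in $G'$, so
\begin{equation}\label{injective}
H(F'_\lambda)/U_0\to S_{U_0}(\ol{\QQ}),\quad g\mapsto\tx g,\quad\text{is injective.}
\end{equation}

The canonical bundle $\omega$ of $S_U$ extends to an ample line bundle on the Baily--Borel compactification $S_U^*$, compatibly with the finite transition maps. It pulls back to the log canonical bundle on a smooth toroidal compactification (\cite{mum}). A \emph{cusp form of weight $k$} is a section of $\omega^k$ on $S_U^*$ that vanishes on the boundary.

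Let $s$ be a cusp form of weight $k$ and $w$ a place of $L$. If $w$ is archimedean, then $S_U\otimes_w\CC$ is again a Shimura variety (\cite{milne}), and we let $\|s\|_w<\infty$ be the supremum of the Petersson norm. If $w$ is finite, let $\DD$ be the closed unit polydisc of dimension $d$ over the completion $\CC_w$ of $\ol{L}_w$, with volume form $dz$, and put
\[
\|s\|_w=\sup_{\varphi\colon\DD\to S_U}|s|_\varphi,\qquad |s|_\varphi=\sup_{\DD}\left|\varphi^*s/(dz)^k\right|.
\]
These norms are submultiplicative, are ultrametric for finite $w$, and do not increase under pullback to a deeper level. They are preserved by the Hecke translations $s\mapsto g^*s$, where $(g^*s)(\tilde y)=s(\tilde yg)$.

Fix \'etale coordinates $t=(t_1,\dots,t_d)$ at $x$, defined over $L$. A form of weight $k$ on any $S_U$ has an expansion $\sum a_\alpha t^\alpha(dt)^k$ at $\tx$, with $a_\alpha\in\ol{\QQ}$.

\begin{lem}\label{cauchy}\leavevmode
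\begin{enumerate}
\item $\|s\|_w$ is finite for all $w$, and is at most $1$ for almost all $w$.
\item There are constants $0<r_w\leq1$, almost all equal to $1$, with the following property. Let $U$ be normal of index $\ell^e$ in $U_0$, and let $s$ be a cusp form of weight $k$ on $S_U$. Then for every absolute value of $\ol{\QQ}$ above $w$,
\[
|a_\alpha|\leq\|s\|_w\,R_w^{-|\alpha|-dk},
\]
where $R_w=r_w|\ell|_w^{3e}$ if $w\mid\ell$, and $R_w=r_w$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $w$ be finite. Cover a smooth toroidal compactification by finitely many affine opens, on each of which $s=u\cdot(\dlog f_1\wedge\dots\wedge\dlog f_d)^k$ with $u$ regular and the $f_i$ rational. By properness there is a constant $C_w$, equal to $1$ for almost all $w$, such that any point over a valued extension of $L_w$ lies in a member of the cover for which $|u|\leq C_w$ at that point. If $\varphi^*s\neq0$, then $\varphi$ is Zariski dominant onto a component, and we apply this to the image of the Gauss point. The operators $\partial/\partial z_j$ do not increase the Gauss norm of a meromorphic function, so $|s|_\varphi\leq C_w$. (Compare \cite{temkin}.)

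(2) The coordinates $t$ identify a neighborhood of $x$ with an open polydisc of some radius $r_w$, and by spreading out we may take $r_w=1$ for almost all $w$. By Cauchy's inequality it is enough to show that $S_U\to S_{U_0}$ splits over the open polydisc of radius $R_w$. This is clear for archimedean $w$, where we also shrink $r_w$ to absorb the Petersson norm of $dt$. For finite $w$, the cover is a succession of $e$ cyclic covers of degree $\ell$. Such a cover of a closed polydisc is obtained by extracting an $\ell$-th root of a unit $1+f$, with $f(0)=0$ and $|f|<1$. It is split if $w\nmid\ell$. If $w\mid\ell$, it splits once the radius is multiplied by $|\ell|^3$.
\end{proof}

\begin{thm}\label{irreducible}
For any adjoint datum, $G_\ell$ lies in no proper parabolic subgroup of $G_{\ol{\QQ}_\ell}$. In particular, $G_\ell$ is semisimple.
\end{thm}

\begin{proof}
The second assertion follows from the first by the Borel--Tits theorem. Suppose the first fails. After projecting to a $\QQ$-simple factor and choosing $F'$ and $\lambda$ suitably, we may assume that $\rho_\lambda$ takes values in a proper parabolic subgroup $P$ of $H_{F'_\lambda}$. Let $\chi$ be a cocharacter defining $P$. It grades $\mf{g}=\Lie G'_{\QQ_\ell}=\bigoplus\mf{g}_j$, and the filtration $\mf{g}_{\geq j}$ is Galois-stable. Put $g_n=\chi(\ell^{-n})$. After enlarging $L$, we have $g_n^{-1}\rho_\lambda(\Gamma_L)g_n\subset U_0$ for all $n\geq0$. The points $\tx g_n\in S_{U_0}$ are then $L$-rational, and they are distinct by \eqref{injective}. We will contradict Northcott's theorem.

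Embed $S_{U_0}$ in projective space by cusp forms $s_i$ of a common weight $k$. The point $\tx g_n$ has homogeneous coordinates $a_{i,n}\in L$, where $a_{i,n}$ is the constant term of $g_n^*s_i$ at $\tx$. By Lemma \ref{cauchy}, the places $w\nmid\ell$ contribute to its height an amount bounded above independently of $n$.

Let $w\mid\ell$, and choose a graded lattice $\mf{g}_{\ZZ_\ell}\subset\mf{g}$. Since the map $\theta$ of Theorem \ref{hodgetate} is surjective and the toroidal compactification is quasi-compact, the $s_i$ are bounded with respect to the integral structure on $\omega$ generated by $\bigwedge^d\theta(\bigwedge^d\mf{g}_{\ZZ_\ell})$. By Hecke-equivariance,
\[
|a_{i,n}|_w\leq C\,\bigl\|\textstyle\bigwedge^d(\theta_{\tx}\circ\Ad g_n)\bigr\|^k\leq C'\,|\ell|_w^{-nke_w},
\]
where $e_w$ is the largest degree in which the linear form $\bigwedge^d\theta_{\tx}$ on $\bigwedge^d\mf{g}$ is non-zero. Let $h_w^{\pm}(j)$ be the multiplicity of the Hodge--Tate weight $\pm1$ in $\mathrm{gr}^j\mf{g}$. The Killing form makes $\mathrm{gr}^{-j}\mf{g}$ dual to $\mathrm{gr}^j\mf{g}$, so
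\[
e_w=\sum_j j\,h_w^+(j)=\sum_{j>0}j\,\bigl(h_w^+(j)-h_w^-(j)\bigr).
\]
This is the Hodge--Tate weight at $w$ of the character $\prod_{j>0}(\det\mathrm{gr}^j\mf{g})^j$. The transfer of that character to $\Gamma_\QQ$ has Hodge--Tate weight $\sum_{w\mid\ell}[L_w:\QQ_\ell]e_w$, so up to a character of finite order it is the corresponding power of the cyclotomic character. It is also pure of weight zero. Hence $\sum_{w\mid\ell}[L_w:\QQ_\ell]e_w=0$, and the points $\tx g_n$ have bounded height.
\end{proof}

\section{Frobenius tori}\label{torisection}

The $\Ad\circ\rho_\ell$ form a $\QQ$-rational compatible system of semisimple representations. By a theorem of Serre (\cite{ser81}, \cite[\S6]{lp}), we may therefore enlarge $L$ so that $\rho_\ell(\Gamma_L)\subset G_\ell(\QQ_\ell)$ for all $\ell$. For almost all places $v$ of $L$, let $\pi_v\in G(\ol{\QQ})$ represent the semisimple class of Frobenius. Let $A_v$ be the identity component of the Zariski closure of $\pi_v^{\ZZ}$.

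\begin{lem}\label{tori}
There is a torus $A\subset G_{\ol{\QQ}}$, with Galois-stable conjugacy class, such that:
\begin{enumerate}
\item $A$ is conjugate to a maximal torus of $G_\ell$ for every $\ell$, and to $A_v$ for a set of $v$ of density one.
\item $G_p$ is split for almost all primes $p$ that split completely in a certain number field.
\item Let $\mc{R}$ be the set of cocharacters of $A$ that are $G$-conjugate to $\sigma(\mu)^{\pm1}$ for some $\sigma\in\Gamma_\QQ$. Then $\mc{R}$ spans $X_*(A)_\QQ$ and meets the conjugacy class of every $\sigma(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\mid p$ have norm $q$. Each place $\mf{p}\mid p$ of $\ol{\QQ}$ defines a rational cocharacter $\nu_{\mf{p}}$ of $A_v$, by $\langle\chi,\nu_{\mf{p}}\rangle=\mathrm{ord}_{\mf{p}}\chi(\pi_v)/\mathrm{ord}_{\mf{p}}q$. These span $X_*(A_v)_\QQ$, by purity and Kronecker's theorem. By the crystalline part of Theorem \ref{compat}, $\nu_{\mf{p}}$ is a Newton cocharacter. Its pairings with the roots are thus rational numbers in $[-1,1]$ with denominator at most $\dim G$, so the $A_v$ fall into finitely many conjugacy classes. The eigenvalues of $\Ad\pi_v$ have bounded degree, so $\pi_v^n\in A_v$ for some $n$ independent of $v$.

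If $v\nmid\ell$, then $A_v$ is conjugate into $G_\ell$. If moreover $\dim A_v<\mathrm{rk}\,G_\ell$, then $\rho_\ell(\Frob_v)^n$ lies in a fixed proper closed subvariety of $G_\ell$, which by \v{C}ebotarev's theorem happens with density zero. This gives (1). The class of $A$ is Galois-stable because that of $\pi_v$ is $\QQ$-rational. For (2), fix $v_0$ with $A_{v_0}$ conjugate to $A$. If $p$ is prime to $v_0$ and splits in the field generated by the eigenvalues of $\Ad\pi_{v_0}$, then Frobenius at $v_0$ provides a split maximal torus of $G_p$.

For (3), take $A=A_v$ and $\mf{p}$ as above. The restriction of $\rho_p$ to $\Gamma_{L_v}$ is crystalline with values in $G_p$. So its isocrystal has a $G_p$-structure, and via $\mf{p}$ the crystalline Frobenius identifies $A$ with a maximal torus of $G_p$ over $\ol{\QQ}_p$. The Hodge cocharacters, one for each embedding of $L_v$, can be conjugated within $G_p$ into $\mc{R}$, by Theorem \ref{hodgetate}. Let $G_p^1$ be the normal subgroup they generate. Modulo $G_p^1$ the representation is crystalline of weight zero, hence unramified, so $\nu_{\mf{p}}$ factors through $G_p^1$. As $G_p$ is semisimple, $X_*(A\cap G_p^1)_\QQ$ is spanned by Weyl conjugates of the Hodge cocharacters. Thus every $\nu_{\mf{p}}$ is in the span of $\mc{R}$. Finally, $\mc{R}$ is non-empty and the class of $A$ is Galois-stable, so $\mc{R}$ meets the class of each $\sigma(\mu)$.
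\end{proof}

\section{Special points}\label{specialsection}

Say that two points of $\mc{S}_\infty(\FF)$ are \emph{linked} if they can be joined by a finite chain of morphisms $C\to\mc{S}_\infty$, where each $C$ is a smooth connected projective curve over $\FF$.

\begin{thm}\label{linked}
Fix $\ell$. There exist a prime $p\neq\ell$ as in Theorem \ref{serretate}, an embedding $\ol{\QQ}\to\CC_p$, a maximal $\QQ$-torus $T\subset G$, and a special point $\tz=[h_z,a_z]$ with $h_z$ factoring through $T_\RR$, such that:
\begin{enumerate}
\item $\tx$ and $\tz$ reduce to linked points of $\mc{S}_\infty(\FF)$.
\item $a_{z,\ell}^{-1}T_{\QQ_\ell}a_{z,\ell}$ contains a maximal torus of $G_\ell$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{tori} we can choose a large $p$ with $G_p$ split, and a place $v\mid p$ with $A_v$ conjugate to $A$. Fix an embedding above $v$, and let $y_0\in\mc{S}_\infty(\FF)$ be the reduction of $\tx$. For a sufficiently divisible $q$, the $q$-Frobenius $\phi$ satisfies $\phi(y_0)=y_0\pi$, where each component $\pi_{\ell'}$ of $\pi\in K^p$ generates a Zariski dense subgroup of a maximal torus of $G_{\ell'}$. (The unipotent part of $\pi_{\ell'}$ is trivial, since it centralizes that torus.)

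\emph{Step 1: a regular self-isogeny.} Choose $\ell'\neq p$ at which $G$ and the torus generated by $\pi_{\ell'}$ are split. The centralizer $Z$ of $\pi_{\ell'}$ is then a split Levi subgroup of $G_{\QQ_{\ell'}}$. Put
\[
\Lambda=\{\gamma\in Z(\QQ_{\ell'})\times K^{p,\ell'}: y_0\gamma=y_0,\ \gamma\pi=\pi\gamma\}.
\]
Since $K^p$ acts freely on $\mc{S}_\infty$, the group $\Lambda$ embeds discretely in $Z(\QQ_{\ell'})$. For $g\in Z(\QQ_{\ell'})$, the image of $y_0g$ in $\mc{S}$ lies in the finite set $\mc{S}(\FF_q)$. If $g,g'$ give the same image, then $y_0g'\kappa=y_0g$ for some $\kappa\in K^p$. Applying $\phi$ shows that $\kappa$ commutes with $\pi$, so $g'\kappa g^{-1}\in\Lambda$. Thus $\Lambda$ is a cocompact lattice in $Z(\QQ_{\ell'})$, and it is Zariski dense by Borel's density theorem. Extensions of $\QQ_{\ell'}$ of bounded degree contain only finitely many roots of unity. So there is $\gamma\in\Lambda$ such that every positive power of $\gamma_{\ell'}$ is regular semisimple in $G$. We may replace $\gamma$ by a power at will.

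Let $b$ be the isocrystal of $y_0$, and let $c_0\in X_\mu(b)(\FF)$ correspond to $\mc{P}_{y_0}$. The element $\gamma$ induces an element $\gamma_p$ of the compact group $\Aut(\mc{P}_{y_0})\subset J_b(\QQ_p)$. It comes from an $\FF$-point of a Hecke correspondence of finite level, so it is defined over a finite field. It therefore commutes with a power of the crystalline Frobenius.

\emph{Step 2: a local fixed point.} The $G_p$-valued crystalline representation $\rho_p|_{\Gamma_{L_v}}$ lifts $b$ to an element of $B(G_p,\mu_v)$, where $\mu_v$ is its Hodge cocharacter (\cite[Proposition 3.5.3]{cs}). A power of the crystalline Frobenius generates a maximal torus $A_p$ in the automorphism group of this $G_p$-isocrystal. We apply the following result of \cite[\S1.1]{kmps}: for a quasi-split group, a minuscule $\mu_v$, and a $\mu_v$-admissible $b$, every maximal torus in the automorphism group of $b$ has a cocharacter that is conjugate to $\mu_v$ and whose Galois average is the Newton cocharacter of $b$.

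Let $\xi$ be the filtration defined by such a cocharacter of $A_p$. It is weakly admissible: its Harder--Narasimhan filtration is $A_p$-stable, and the Hodge and Newton degrees agree on all $A_p$-stable subobjects. So $\xi$ is a classical point of the admissible period domain of $(G,b,\mu)$. It is fixed by $\gamma_p$, which centralizes $A_p$.

The period domain is connected (\cite{gl}), and the generic fiber of $\mc{M}$ is an \'etale covering space of it. So every connected component of the generic fiber has a classical point above $\xi$. The specialization map to $X_\mu(b)$ is continuous (\cite{gle}). Hence there is such a point $z$ whose specialization $c_1$ lies in the connected component of $c_0$. Join $c_0$ to $c_1$ by a chain of perfections of smooth projective curves mapping to $X_\mu(b)$. An open subgroup of $\Aut(\mc{P}_{y_0})$ fixes this bounded chain pointwise. Also, $\gamma_p$ acts on the fiber above $\xi$, a set of lattices in a Galois representation, through a compact element. After replacing $\gamma$ by a power, we may thus assume that $\gamma_p$ fixes $z$ and the whole chain.

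\emph{Step 3: lifting the chain.} Say that $y\in\mc{S}_\infty(\FF)$ \emph{realizes} a point $c$ of the chain if $y\gamma=y$ and there is an isomorphism $\mc{P}_y\cong\mc{P}_c$ carrying the automorphism induced by $\gamma$ to $\gamma_p$. Thus $y_0$ realizes $c_0$. Let $c',c''$ be points of a curve $C$ of the chain, and suppose that $y'$ realizes $c'$. We claim that $c''$ is realized by a point linked to $y'$.

Let $\Omega$ be a completed algebraic closure of the local field of $C$ at $c'$. The tautological point $\Spec\mc{O}_\Omega\to C$ gives a $\gamma_p$-fixed point of the formal completion of $\mc{M}$ at $c'$. Theorem \ref{serretate}(3) converts it into a $\gamma$-fixed map $\Spec\mc{O}_\Omega\to\mc{S}_\infty$ centered at $y'$. Over $\Omega$, the crystal of this map is equivariantly isomorphic to the one coming from $C$. Let $Y$ be the Zariski closure of its image. By Lemma \ref{fixed} below, $Y$ is proper and its isocrystal is pointwise isomorphic to $b$. The isomorphisms with the constant isocrystal $b$ then form a pro-\'etale $J_b(\QQ_p)$-torsor on the perfection of $Y$ (\cite[Theorem I.2.1]{fs}).

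Choose another valuation ring $V$ of the abstract field $\Omega$, with residue field $\FF$, that dominates the local ring of $C$ at $c''$. By properness our $\Omega$-point of $Y$ extends to $V$; let $y''$ be its center. Since $V$ is strictly henselian, the given $\Omega$-point of the torsor also extends to $V$. This yields a $V$-point of $X_\mu(b)$ that agrees generically, hence everywhere, with the $V$-point of $C$. So $y''$ realizes $c''$. The points $y'$ and $y''$ lie on the irreducible proper variety $Y$, so they are linked. This proves the claim.

\emph{Step 4.} By induction $c_1$ is realized by a point $y_1$ linked to $y_0$. By Theorem \ref{serretate}(3), $z$ corresponds to a $\gamma$-fixed point of $\Sh_{K_p}$ in characteristic zero that reduces to $y_1$. Embed its field of definition in $\CC$, compatibly with $\ol{\QQ}$, and write it as $[h_z,a_z]$. Then there is $\delta\in G(\QQ)$ that fixes $h_z$ and satisfies $\gamma=a_z^{-1}\delta a_z$ in $G(\Af^p)$. So $\delta$ is regular semisimple, and $h_z$ factors through the maximal torus $T=Z_G(\delta)^0$. In particular the point is special, hence algebraic. Finally $\pi_\ell$ commutes with $\gamma_\ell$, which gives (2).
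\end{proof}

It remains to prove the lemma used in Step 3.

\begin{lem}\label{fixed}
Let $Y\subset\mc{S}_{\infty,\FF}$ be an integral closed subscheme fixed pointwise by $\gamma$. Then $Y$ is proper over $\FF$, and the isomorphism class of the isocrystal is constant on $Y$.
\end{lem}

\begin{proof}
Let $Y_0$ be the normalization of the image of $Y$ in $\mc{S}_\FF$. A connected component of the $K^p$-torsor over $Y_0$ maps onto $Y$. Its stabilizer $\Delta\subset K^p$ is the geometric monodromy group of $Y_0$. For $\delta\in\Delta$, the commutator of $\delta$ and $\gamma$ fixes $Y$ pointwise. For $\delta$ near $1$ it also lies in $K^p$, and so is trivial. Thus an open subgroup of $\Delta_{\ell'}$ lies in a torus. The connected geometric monodromy group of a pure sheaf is semisimple (\cite[1.3.9, 3.4.1]{del80}), so $\Delta_{\ell'}$ is finite.

Pass to a finite \'etale cover of $Y_0$ on which the $\ell'$-adic local system is trivial, and descend it to a finite field over which it has a point. There the Frobenius class of a closed point depends only on its degree. By Theorem \ref{compat} the same is true in every other realization. By \v{C}ebotarev's theorem and geometric semisimplicity, all the prime-to-$p$ local systems are geometrically trivial on this cover. So $\Delta$ is finite, and $Y$ is finite over its image in $\mc{S}_\FF$. The crystalline realization shows that the Newton point is constant, and the Kottwitz invariant is determined by $\mu$.

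As $p$ is large, we may assume that $\mc{S}$ is the complement of a relative normal crossings divisor in a smooth projective model of a toroidal compactification. The local monodromies at a boundary point are commuting unipotent elements with linearly independent logarithms. By Abhyankar's lemma, a curve in $\mc{S}_\FF$ whose closure meets the boundary has infinite $\ell'$-adic geometric monodromy. So the image of $Y$ is closed in the compactification.
\end{proof}

\section{Hecke orbits}\label{heckesection}

We return to the notation of \S\ref{irrsection}, and we assume:
\begin{itemize}
\item[$(*)$] $F'\neq F$, and for every field $F\subset F''\subsetneq F'$, the place $\lambda$ is not the only place of $F'$ above $\lambda|_{F''}$.
\end{itemize}
Let $S$ be the connected component of $S_{U_0,\CC}$ that contains $x$. The \emph{degree} of a closed subset of $S$ is the sum of the $\omega$-degrees of the closures in $S^*$ of its irreducible components. Let $\Phi\subset H(F'_\lambda)$ be a discrete free subgroup of rank two, contained in the image of $H^{\mathrm{sc}}(F'_\lambda)$, and write $|g|$ for the word length. The points $\tx g$, for $g\in\Phi$, lie in $S$.

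\begin{thm}\label{zero}
For every $\beta>0$ and all sufficiently large $m$, no proper closed subset of $S$ of degree at most $m^\beta$ contains all the points $\tx g$ with $g\in\Phi$ and $|g|\leq m$.
\end{thm}

Let $X^+$ be the component of $X'$ containing $h$. For $g\in\Phi$, let $u_g\colon X^+\to S$ be the covering map $\xi\mapsto[\xi,ag]$, so that $u_g(h)=\tx g$. A \emph{branch} is an irreducible analytic component $B\ni h$ of $u_g^{-1}(W)$, for some $g\in\Phi$ and some irreducible closed subvariety $W\subsetneq S$. For any $g'\in\Phi$, the set $u_{g'}(B)$ is then an irreducible component of the image of $W$ under the Hecke correspondence $U_0g^{-1}g'U_0$, and it passes through $\tx g'$.

\begin{lem}\label{branch}
For every branch $B$ and every finite set $\Sigma\subset\Phi$, the degree of $\bigcup_{g\in\Sigma}u_g(B)$ is at least $\#\Sigma$.
\end{lem}

\begin{proof}
Let $\Delta$ be the group of $\delta\in G'(\QQ)$ with $\delta B=B$ and $a^{-1}\delta a\in K^\lambda H(F'_\lambda)$. We first show that $\Delta$ is bounded at $\lambda$.

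The generic Mumford--Tate group of $B$ contains $G$. A $\QQ$-subalgebra of $\Lie H\otimes_FF'$ containing $\Lie H$ has the form $\Lie H\otimes_FF''$ for an intermediate field $F''$. So the generic Mumford--Tate group is $\Res_{F''/\QQ}H_{F''}$. This group is its own normalizer in $G'$, whence $\Delta\subset H(F'')$. If $F''\neq F'$, then by $(*)$ there is a place other than $\lambda$ above $\lambda|_{F''}$. The group $\Delta$ is bounded there, and so it is bounded at $\lambda$.

If $F''=F'$, then $\dim B>0$, because $F'\neq F$. The monodromy group $\Delta_1\subset\Delta$ of $u_1(B)$ is then infinite, and so it is Zariski dense in the $\QQ$-simple group $G'$ by \cite[Theorem 1]{andre}. Hence the Lie algebra of the closure of $\Delta$ in $\Aut(X^+)$ is an ideal. If it were non-zero, $B$ would be stable under a non-compact simple factor of $G'(\RR)^+$. Then $u_1(B)$ would be dense in $S$, since the arithmetic subgroups of $G'$ are irreducible lattices. So $\Delta$ is discrete in $\Aut(X^+)$. As $\Delta_1\backslash B$ has finite volume, $\Delta_1$ has finite index in $\Delta$, and again $\Delta$ is bounded at $\lambda$.

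Choose a compact open $U$ containing $a_\lambda^{-1}\Delta a_\lambda$, and let $\Delta_g\subset\Delta$ be the stabilizer of $gU_0\in H(F'_\lambda)/U_0$. The image of $B$ in $S_U$ is a subvariety, generically isomorphic to $\Delta\backslash B$, and it has $\omega$-degree at least $1$. The variety $u_g(B)$ is generically isomorphic to $\Delta_g\backslash B$. So $\deg u_g(B)\geq[\Delta:\Delta_g]$. On the other hand, if $u_{g'}(B)=u_g(B)$, then $g'U_0$ lies in the $\Delta$-orbit of $gU_0$, by the irreducibility of $B$ and the countability of $G'(\QQ)$. Since $\Phi\cap U_0=1$, there are at most $[\Delta:\Delta_g]$ such $g'$ in $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Suppose the assertion fails for arbitrarily large $m$; implied constants below are independent of $m$. By descending induction on $j\leq d-1$, we construct a closed subset $V_j\subset S$ of dimension at most $j$ and degree $m^{O(1)}$, with the following property: every $g\in\Phi$ with $|g|\leq m/2^{d-j}$ lies within distance $r=O(\log m)$ of the set
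\[
\Phi_j=\{g\in\Phi:\tx g\in V_j\}.
\]
The hypothesis provides $V_{d-1}$, and the existence of $V_{-1}$ is absurd.

Given $V_j$, with $j\geq 0$, let $\mc{W}$ be the set of its components of dimension $j$. Let $\mc{W}'$ be the set of components of their images under the correspondences $U_0\epsilon U_0$, for $\epsilon\in\Phi$ with $|\epsilon|\leq2r+1$. Let $V_{j-1}$ be the union of the components of $V_j$ of dimension less than $j$ and of the intersections $W\cap W'$, for $W\in\mc{W}$ and $W'\in\mc{W}'$ distinct. The number and the degrees of these correspondences are $e^{O(r)}$. So $V_{j-1}$ has degree $m^{O(1)}$, by B\'ezout's theorem.

Choose $r'=O(\log m)$ with $3^{r'-r}>2\deg V_j$. Suppose that some $g_0$ with $|g_0|\leq m/2^{d-j+1}$ is at distance more than $r+r'$ from $\Phi_{j-1}$. Let $\Sigma$ be the set of elements of $\Phi_j$ within distance $r$ of the ball of radius $r'$ around $g_0$. Every element of that ball is within distance $r$ of $\Sigma$. Hence $\#\Sigma\geq3^{r'-r}/2>\deg V_j$, and $\Sigma$ is connected by steps of length at most $2r+1$. Moreover $\Sigma$ does not meet $\Phi_{j-1}$.

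Pick an element of $\Sigma$, a member of $\mc{W}$ through the corresponding point, and a branch $B$ of it there. We claim that $u_g(B)\in\mc{W}$ for all $g\in\Sigma$. Indeed, suppose this holds for $g$, and let $g'\in\Sigma$ be within distance $2r+1$ of $g$. Then $\tx g'$ lies on $u_{g'}(B)\in\mc{W}'$. It also lies on some $W\in\mc{W}$, and not on $V_{j-1}$, so $u_{g'}(B)=W$. This proves the claim. Lemma \ref{branch} now gives $\deg V_j\geq\#\Sigma$, a contradiction. So $V_{j-1}$ has the required property, with $r+r'$ in place of $r$.
\end{proof}

\section{The center}\label{centersection}

In this section we complete the proof of Theorem \ref{centerintro}.

\begin{thm}\label{center}
Let $G=\Res_{F/\QQ}H$, let $\lambda_0\mid\ell$ be a place of $F$, and let $M$ be the Zariski closure of the image of $\Gamma_L$ in $H_{F_{\lambda_0}}$. Then $M$ has trivial center.
\end{thm}

Recall that we have enlarged $L$ so that $M$ is connected. Suppose that $Z_M\neq1$, and take $p$, $T=\Res_{F/\QQ}T_1$ and $\tz$ as in Theorem \ref{linked}. We abbreviate the components of $a_z$ at places above $\ell$ by $a_z$.

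We first choose $F'$ and $\lambda$. The center lies in every maximal torus of $M$, so $a_zZ_Ma_z^{-1}$ is a finite subgroup of $T_1$. Its field of definition is a finite extension $F_1\subset F_{\lambda_0}$ of $F$. The group $T(\RR)$ centralizes $h_z$ and so is compact. Hence every complex conjugation acts on $X^*(T_1)$ by $-1$, and $F_1$ is totally real. Let $N_1\subset H_{F_1}$ be the connected centralizer of $a_zZ_Ma_z^{-1}$. It is a proper reductive subgroup containing $T_1$. Over $F_{\lambda_0}$ it contains $a_zMa_z^{-1}$, so it is not a torus.

Let $E/F_{\lambda_0}$ be a finite extension splitting $N_1$. By weak approximation there is a totally real extension $F_2/F$, of some degree $f>[E:F_{\lambda_0}]$, that has $E$ as a completion and is such that $F'=F_1F_2$ has Galois closure with group $\mf{S}_f$ over $F_1$. Let $\lambda$ be the place of $F'$ given by the embeddings of $F_1$ and $F_2$ in $E$. Then $(*)$ holds. Indeed, let $F''\subsetneq F'$ be an intermediate field. The image of $\Gamma_{F''}$ in $\mf{S}_f$ is $\mf{S}_{f-1}$ or $\mf{S}_f$. In the first case $F''\supset F_2$, and $\lambda$ has local degree one over $F''$. In the second, $[F':F'']\geq f$ exceeds the local degree.

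We use the notation of \S\ref{irrsection} for this choice, taking $K^\lambda$ to contain $K_p$. Let $v$ be the place of $L$ given by the embedding of Theorem \ref{linked}. Put $N=a_z^{-1}N_1(F'_\lambda)a_z$, so that $\rho_\lambda(\Gamma_L)\subset N\cap U_0$. Let $N^+\subset N$ be the normal subgroup coming from the simply connected cover of $N_1^{\mathrm{der}}$. It contains the image of $\mathrm{SL}_2(F'_\lambda)$ under a root homomorphism, and hence a discrete free subgroup $\Phi$ of rank two.

Fix a $U_0$-stable lattice in the Lie algebra of $H(F'_\lambda)$, and let $U(n)\subset U_0$ be the subgroup acting trivially on it modulo $\ell^n$. Set
\[
U_n=(N\cap U_0)\,U(n).
\]
The image of $\tx$ in $S_{U_n}$ is $L$-rational, so the geometric component $S_n$ containing it is defined over $L$. Let $D_n$ be the degree of $S_n\to S_0$. By strong approximation, the geometric monodromy group of the tower over $S_0$ is open in $U_0$. Since $N_1$ is a proper subgroup, $D_n$ is bounded below by a constant multiple of $\ell^n$.

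The next lemma says that vanishing along $\tz N^+$ imposes a number of conditions that does not grow with $n$.

\begin{lem}\label{multiplicity}
After enlarging $L$, there are finitely many $g_i\in N^+$ and an integer $C_1$ with the following properties for all $n$. The points $\tz g_i\in S_{U_n}$ are $L$-rational. If $\tau\geq k$, then a cusp form of weight $k$ on $S_{U_n}$ that vanishes to order at least $C_1\tau$ at each $\tz g_i$ vanishes to order at least $\tau$ at $\tz g$, for all $g\in N^+$.
\end{lem}

\begin{proof}
Let $\mathbf{N}=\Res_{F'/\QQ}N_{1,F'}$, which contains $T$, and consider
\[
Y=\mathbf{N}(\QQ)\backslash\bigl(\mathbf{N}(\RR)h_z\times\mathbf{N}(\Af)\bigr)/\bigl(\mathbf{N}(\Af)\cap a_zK^\lambda U_0a_z^{-1}\bigr).
\]
This is a finite union of arithmetic quotients of Hermitian symmetric domains. For every $n$, the formula $[\xi,g]\mapsto[\xi,ga_z]$ defines a holomorphic map $Y\to S_{U_n}(\CC)$ whose image contains $\tz N$. Choose one point $\tz g_i$ on each component of $Y$ that meets $\tz N^+$. By the reciprocity law, an open subgroup of $\Gamma_L$ acts on $\tz$ through a continuous homomorphism to $a_z^{-1}T(\Af)a_z$. So a single open subgroup fixes the images of the $\tz g_i$ in all the $S_{U_n}$.

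Suppose that a cusp form $s$ of weight $k$ has generic order $j<\tau$ along the component $Y_i$ through $\tz g_i$. Its leading term is a non-zero holomorphic section $\vartheta$ of the pullback of $\omega^k\otimes\Sym^j\Omega^1$ to $Y_i$. The invariant norm of $\vartheta$ is bounded, by Cauchy's inequality on $X'$ and the boundedness of the Petersson norm of $s$. Let $\eta$ be an invariant K\"ahler form on $Y_i$. The curvature of the homogeneous bundle $\Omega^1$ is bounded, so $dd^c\log\|\vartheta\|\geq-C(k+j)\eta$, with $C$ depending only on $Y$.

Take a general complete intersection curve of fixed degree through $\tz g_i$ in the quasi-projective variety $Y_i$, on which $\vartheta$ is not identically zero. Its $\eta$-volume is bounded in terms of its Euler characteristic by the Ahlfors--Schwarz lemma, and hence by a constant depending only on $Y$. Since $\log\|\vartheta\|$ is bounded above near the punctures, integrating the Poincar\'e--Lelong formula over the curve shows that $\vartheta$ has at most $C'(k+j)$ zeros on it. So $s$ vanishes at $\tz g_i$ to order at most $j+C'(k+j)$. (If $Y_i$ is a point, this is trivial.) Any integer $C_1>2C'+1$ works.
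\end{proof}

Next we use the chain of curves to pass from $\tz$ to $\tx$.

\begin{lem}\label{propagation}
There are $c>0$ and $0<r\leq1$ with the following property. Let $s$ be a cusp form of weight $k$ on some $S_U$, with $\|s\|_v\leq1$, that vanishes to order at least $\tau$ at $\tz$. Then its expansion at $\tx$ satisfies $|a_\alpha|\leq e^{-c\tau}r^{-|\alpha|-dk}$ in $\CC_p$.
\end{lem}

\begin{proof}
We work with Berkovich spaces over $\CC_p$, and with the pro-$\ell$ tower $\varprojlim S_U\to S_{U_0}$. A \emph{chart} at a $\CC_p$-point of the tower is an open immersion $\varphi\colon\DD\to S_{U_0}$ of rigid spaces, centered at its image and lifted to the tower through the given point. Call the point \emph{good} if there are a chart $\varphi$ and $c>0$ such that $|s|_\varphi\leq e^{-c\tau}$ for all $s$ and $\tau$ as in the statement. By the Schwarz lemma, $\tz$ is good. We must show that $\tx$ is good.

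Let $C\to\mc{S}_\infty$ be a curve of the chain linking the two reductions, and lift $C$ to a smooth projective curve $\mc{C}$ over $W(\FF)$. The tube of the graph of $C$ in $\mc{C}\times\mc{S}$ is fibered in open polydiscs over the generic fiber of $\mc{C}$. It is connected and has no boundary. The torsor $\mc{S}_\infty$ is trivial on the graph, hence on the tube. So the tube maps to $\Sh_{K_p}$, and its image contains every $\CC_p$-point that reduces into the image of $C$. In a connected boundaryless space, any two $\CC_p$-points can be joined by a chain of smooth connected boundaryless curves (\cite[Theorem 4.1.1]{ber07}). It therefore suffices to show that if such a curve $V$ maps to the tower, and one of its $\CC_p$-points is good, then all of them are. This may be checked locally on $V$.

Using \'etale coordinates and shrinking $V$, extend $V\to S_{U_0}$ to a map $\psi\colon V\times\DD\to S_{U_0}$ whose restriction $\psi_y$ to each fiber is an open immersion centered at the image of $y$. Since $\ell\neq p$, we have $H^1(V\times\DD,\ZZ/\ell)=H^1(V,\ZZ/\ell)$ (\cite[\S7.4]{ber93}), and so $\psi$ lifts to the tower. Write
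\[
\psi_y^*s=\sum f_\alpha(y)z^\alpha(dz)^k.
\]
The $f_\alpha$ are analytic on $V$, and $|f_\alpha|\leq1$ because $\|s\|_v\leq1$. Suppose that $y_0$ is good. After rescaling $\DD$, the map $\psi_y$ factors through the given chart at $y_0$ for all $y$ in a small closed disc $V_0\ni y_0$. Then $|f_\alpha|\leq e^{-c\tau}$ on $V_0$.

Let $y_1$ be another $\CC_p$-point, and choose a connected affinoid in $V$ whose interior contains $V_0$ and a path from $V_0$ to $y_1$. The harmonic measure $\epsilon$ of $V_0$ at $y_1$ in this affinoid is positive. The functions $\log|f_\alpha|$ are subharmonic, so the maximum principle (\cite{thu}) gives $|f_\alpha(y_1)|\leq e^{-\epsilon c\tau}$. Thus $y_1$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{center}]
Fix a large $n$ and put $D=D_n$. The positive constants $c_i$ and $C_i$ below are independent of $n$ and of the weight $k$, which will be taken large in terms of $n$. We extend forms on $S_n$ by zero to $S_{U_n}$.

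\emph{The auxiliary form.} Fix algebraically independent cusp forms $s_0,\dots,s_d$ of a common weight on $S_0$. Choose cusp forms $f_1,\dots,f_D$ of a common weight on $S_n$, linearly independent over the function field of $S_0$. By Lemma \ref{cauchy}(1), we may scale all of these to have norm at most $1$ at the finite places. Let $k$ be a large weight that is attained by products of an $f_i$ and a monomial in the $s_j$. These products form a basis of a free abelian group $\mathscr{L}$ of rank at least $c_1Dk^d$, and their archimedean norms are at most $e^{C_2k}$.

Put $\tau=\lfloor c_2D^{1/(d+1)}\rfloor k$. Let $\mathscr{L}_0\subset\mathscr{L}$ be the subgroup of forms vanishing to order at least $C_1\tau$ at the $L$-rational points $\tz g_i$. The quotient $\mathscr{L}/\mathscr{L}_0$ is free of rank at most $C_3\tau^d$. For $c_2$ small enough we therefore have
\[
[\mathscr{L}:\mathscr{L}_0+p^\tau\mathscr{L}]\leq p^{C_3\tau^{d+1}}<2^{k\,\mathrm{rk}\,\mathscr{L}}.
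\]
By the pigeonhole principle there is a non-zero form
\[
s=s'+p^\tau s'',\qquad s'\in\mathscr{L}_0,\quad s''\in\mathscr{L},
\]
whose coordinates in our basis have absolute value at most $2^k$. It satisfies $\|s\|_w\leq e^{C_4k}$ at the archimedean places. At the finite places, $s$, $s'$ and $s''$ have norm at most $1$. By Lemma \ref{multiplicity}, $g^*s'$ vanishes to order at least $\tau$ at $\tz$ for every $g\in N^+$.

\emph{Extrapolation.} Put $m=\lfloor c_3D^{1/(d+1)}\rfloor$. We claim that if $c_3$ is small enough, then $s$ vanishes to order at least $k$ at $\tx g$, for all $g\in\Phi$ with $|g|\leq m$. Let $a_\alpha$ be a coefficient of the expansion of $g^*s$ at $\tx$, with $|\alpha|<k$.

The form $g^*s$ has level $gU_ng^{-1}$, which contains a normal subgroup of $U_0$ of index at most $\ell^{C_5(n+m)}$. By Lemma \ref{cauchy}(2), the places not above $v$ contribute at most $C_6k(n+m)$ to the normalized sum of the logarithmic absolute values of $a_\alpha$.

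Now consider the places above $v$. For $\sigma\in\Gamma_L$ we have $\sigma(\tx)=\tx\rho(\sigma)$, with $\rho_\lambda(\sigma)\in N\cap U_n$. So $\sigma(a_\alpha)$ is the corresponding coefficient of $g'^*s$, where
\[
g'=\rho_\lambda(\sigma)\,g\,\rho_\lambda(\sigma)^{-1}\in N^+.
\]
Apply Lemma \ref{propagation} to $g'^*s'$ and Lemma \ref{cauchy}(2) to $g'^*s''$. We obtain $\log|a_\alpha|\leq C_7k-c_4\tau$ at \emph{every} place above $v$. If $a_\alpha\neq0$, the product formula gives
\[
\tau\leq C_8k(n+m).
\]
But $n=O(\log D)$, so this is false when $c_3$ is small and $n$ is large. The claim follows.

\emph{Conclusion.} Fix a finite morphism $S_0^*\to\mathbb{P}^d$ defined by sections of a power of $\omega$. The divisor of $s$ pushes forward to a hypersurface in $\mathbb{P}^d$ of degree at most $C_9Dk$, with multiplicity at least $k$ at the images of the points $\tx g$, $|g|\leq m$. The theorem of Waldschmidt and Skoda (\cite{wald}, \cite[\S10.1]{laz}) states that if a hypersurface of degree $\delta$ in $\mathbb{P}^d_\CC$ has multiplicity at least $k$ at each point of a finite set, then that set lies on a hypersurface of degree at most $d\delta/k$. Pulling back to $S_0$, we find a proper closed subset of degree at most $C_{10}D\leq m^{d+2}$ that contains all $\tx g$ with $|g|\leq m$. As $n\to\infty$, this contradicts Theorem \ref{zero}.
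\end{proof}

\section{Exceptional Shimura varieties}\label{excsection}

We now combine Theorem \ref{centerintro} with Lemma \ref{tori}. In type $D_4$, the terms ``vector'' and ``half-spin'' below may refer to any two of the three classes of minuscule coweights.

\begin{lem}\label{lie}
Let $H$ be a simple adjoint group of type $D_n$ \textup{(}$n\geq4$\textup{)}, $E_6$ or $E_7$ over an algebraically closed field of characteristic zero. Let $M\subset H$ be a connected subgroup with trivial center that lies in no proper parabolic subgroup. Assume that the minuscule coweights of $H$ that lie in a maximal torus of $M$ span its rational cocharacter space. In type $D_n$, assume that they include a vector coweight and a half-spin coweight. Then $M=H$.
\end{lem}

\begin{proof}
The group $M$ is semisimple; put $\mf{m}=\Lie M$. In this proof $\mu$ denotes a minuscule coweight of $H$ lying in $M$, and $\mf{m}_{\pm1}$ are its non-zero weight spaces. We use two observations.

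(a) Let $N\supset M$ be connected. Then $N$ is semisimple, and the image of $M$ in each simple factor of $N^{\mathrm{ad}}$ lies in no proper parabolic subgroup. In particular this image is non-trivial, so some $\mu$ has non-trivial, and hence minuscule, projection to that factor. Thus $N$ has no factor of type $G_2$ or $F_4$.

(b) An irreducible semisimple subalgebra of $\mf{sl}(W)$ that contains a coweight with weight multiplicities $(1,\dim W-1)$ is all of $\mf{sl}(W)$. The same holds for $\mf{so}(W)$ and a vector coweight. Indeed, $W$ is generated from the highest weight line by the part of weight $-1$. So that part is the whole nilradical, and so is the part of weight $1$, which has the same dimension.

\emph{Type $D_n$.} The standard representation $W$ is an orthogonal sum of irreducible $\mf{m}$-modules. A vector coweight acts non-trivially on exactly one summand $W_1$, and its spaces $\mf{m}_{\pm1}$ lie in $\mf{so}(W_1)$. By (b), $\mf{so}(W_1)$ is an ideal of $\mf{m}$. A half-spin coweight has no zero weight on $W_1$, so $\dim W_1$ is even. The element $-1\in\mathrm{SO}(W_1)$ is then central in $M$. So it is trivial in $H$, which forces $W_1=W$.

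\emph{Types $E_6$ and $E_7$.} Suppose that $M$ lies in a maximal connected proper subgroup $N$. By (a), each simple factor of $N$ has a long root vector lying in the abelian nilradical attached to some $\mu$. Every element of that nilradical is conjugate to a sum of at most three root vectors for mutually orthogonal roots (\cite{rrs}). So each factor has Dynkin index at most $3$. In Dynkin's classification (\cite{dyn}), the maximal semisimple subgroups that are not of maximal rank and have no factor $G_2$ or $F_4$ are as follows: $A_2$ (index $9$) and $C_4$ in $E_6$; and $A_1$ (index $231$ or $399$), $A_2$ (index $21$) and $A_1A_1$ (indices $24$ and $15$) in $E_7$. Only $C_4$ survives the bound on the index. It is excluded because it acts self-dually on the $27$-dimensional representation, where the weights of $\mu$ are not symmetric.

So $N$ has maximal rank. It then has non-trivial center, and $M\neq N$. The possible $\mu$ correspond to the weights of the minuscule representations, whose restrictions to $N$ are, up to duality in the factors:
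\[
\begin{array}{ll}
A_1A_5\subset E_6: & (2,6)+(1,15),\\
A_2^3\subset E_6: & (3,3,1)+(1,3,3)+(3,1,3),\\
A_2A_5\subset E_7: & (3,6)+(3,6)+(1,20),\\
A_7\subset E_7: & 28+28,\\
A_1D_6\subset E_7: & (2,12)+(1,32).
\end{array}
\]

For $A_1A_5$ and $A_2A_5$, take $\mu$ non-trivial on the first factor. By (b), $M$ surjects onto both factors, so $M=N$. For $A_2^3$, (a) and (b) show that $M$ surjects onto each factor. Every $\mu$ is non-trivial on exactly two factors. If $M$ were diagonal in two of them, no $\mu$ could be non-trivial on the third. So again $M=N$.

For $A_7$, the $8$-dimensional representation of $\mf{m}$ is irreducible, and every $\mu$ acts on it with multiplicities $(2,6)$. If $\mf{m}$ were not simple, there would be a tensor factor of dimension two, and a $\mu$ non-trivial on it would have multiplicities $(4,4)$. So $\mf{m}$ is simple, with an irreducible representation of dimension $8$ that is not self-dual. Hence $M=N$.

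For $A_1D_6$, take $\mu$ non-trivial on $A_1$. It is a vector coweight on $D_6$; let $W_1$ be the summand of the $12$-dimensional representation on which it acts non-trivially. The ideal $\mf{m}'$ generated by $\mf{m}_{\pm1}$ lies in $\mf{sl}_2\oplus\mf{so}(W_1)$, and by (b) it surjects onto both summands. If $\mf{m}'\supset\mf{sl}_2$, or if $\dim W_1=4$, then $M$ has a normal subgroup that is a root $\mathrm{SL}_2$ of $H$. Its center is non-trivial in $H$ and central in $M$, which is impossible. Otherwise $\dim W_1=3$, and $\mf{m}'$ is an $\mf{sl}_2$ with semisimple element $2\mu$. This is the class $(3A_1)''$, with centralizer $F_4$. So $M\subset A_1F_4$, contrary to (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Deligne's classification (\cite[1.3.9, 2.3.8]{del79}), each simple factor $H$ of $G_{\ol{\QQ}}$ has type $E_6$, $E_7$ or $D_n$. In type $D_n$, the Galois conjugates of $\mu$ project to both vector and half-spin coweights of $H$, and to all three classes if $n=4$. By Theorem \ref{centerintro} and Lemma \ref{tori}(3), Lemma \ref{lie} applies to the image of $G_\ell$ in $H$. Together with Theorem \ref{irreducible}, this proves (1).

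By Goursat's lemma, $G_\ell$ is then a product of diagonal subgroups over $\ol{\QQ}_\ell$. Up to conjugacy it is determined by a partition of the simple factors, together with identifications of the Dynkin diagrams within each part; that is, by a quotient $\mc{D}\to\mc{D}_0$. This quotient can be read off from the torus $A$ of Lemma \ref{tori}. Two factors lie in the same part exactly when the image of $A$ in their product is not a maximal torus. In that case the image is the graph of an isomorphism of root data, which gives the identification of diagrams. The conjugacy class of $A$ is independent of $\ell$, whence (2).

That class is also Galois-stable, and $A$ contains a conjugate of $\mu$. So $\mc{D}\to\mc{D}_0$ is a folding. If $(G,X)$ is primitive it is an isomorphism, and $G_\ell=G_{\QQ_\ell}$. The Lie algebra of $\rho_\ell(\Gamma_L)$ contains the derived algebra of its algebraic envelope, so $\rho_\ell(\Gamma_L)$ is open.
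\end{proof}

\begin{proof}[Proof of Corollary \ref{simplecor}]
The Galois group permutes the components of $\mc{D}$ transitively. So all fibers of a folding have the same size, and this size divides both $[F:\QQ]$ and the number of special nodes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{productcor}]
By Theorem \ref{irreducible}, $G_\ell$ is semisimple. If it were not the product of its projections, some simple ideal $\mf{n}$ of its Lie algebra over $\ol{\QQ}_\ell$ would map non-trivially both to an exceptional factor $H$ and to a factor $H'$ of abelian type. By Theorem \ref{mainthm}(1), $\mf{n}\cong\Lie H$. Now $\Lie H'$ has a faithful representation on which the weights of each Galois conjugate of $\mu$ differ by at most $1$. Restrict it to $\Lie G_\ell$, and apply Lemma \ref{tori}(3) to an irreducible constituent on which $\mf{n}$ acts non-trivially. Its tensor factor belonging to $\mf{n}$ is a non-trivial representation of $\Lie H$ with the same property. By \cite[1.3.9]{del79}, an exceptional factor has no such representation.
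\end{proof}

\begin{thebibliography}{KMPS22}

\bibitem[And92]{andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).

\bibitem[BST24]{bst} B.~Bakker, A.~N.~Shankar, and J.~Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.

\bibitem[BST25]{bst2} B.~Bakker, A.~N.~Shankar, and J.~Tsimerman, \emph{Finiteness of function field-valued points on exceptional Shimura varieties}, arXiv:2511.18206.

\bibitem[Ber93]{ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[Ber07]{ber07} V.~Berkovich, \emph{Integration of one-forms on $p$-adic analytic spaces}, Ann. of Math. Stud. \textbf{162}, 2007.

\bibitem[CS17]{cs} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

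\bibitem[CZ02]{cz} P.~Corvaja and U.~Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002).

\bibitem[Del79]{del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, Part 2, 1979.

\bibitem[Del80]{del80} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Del12]{del12} P.~Deligne, \emph{Finitude de l'extension de $\QQ$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. \textbf{12} (2012).

\bibitem[DLLZ23]{dllz} H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Dyn52]{dyn} E.~B.~Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras}, Mat. Sbornik \textbf{30} (1952).

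\bibitem[Fal83]{fal} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem[FS21]{fs} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Gle21]{gle} I.~Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.

\bibitem[GL22]{gl} I.~Gleason and J.~Louren\c{c}o, \emph{On the connectedness of $p$-adic period domains}, arXiv:2210.08625.

\bibitem[HKKP25]{hkkp} J.~Huryn, K.~Kedlaya, C.~Klevdal, and S.~Patrikis, \emph{Compatibility of $F$-isocrystals on adjoint Shimura varieties}, preprint, 2025.

\bibitem[HZ24]{hz} J.~Huryn and Y.~Zhang, \emph{Transport of Zariski density in compatible collections of $G$-representations}, arXiv:2411.08259.

\bibitem[Ito23]{ito} K.~Ito, \emph{Deformation theory for prismatic $G$-displays}, arXiv:2306.05361.

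\bibitem[Kat14]{kato} K.~Kato, \emph{Heights of motives}, Proc. Japan Acad. Ser. A \textbf{90} (2014).

\bibitem[Kis17]{kisin} M.~Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[KMPS22]{kmps} M.~Kisin, K.~Madapusi Pera, and S.~W.~Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. \textbf{171} (2022).

\bibitem[KP23]{kp} C.~Klevdal and S.~Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on Shimura varieties}, arXiv:2303.03863.

\bibitem[KY14]{ky} B.~Klingler and A.~Yafaev, \emph{The Andr\'e--Oort conjecture}, Ann. of Math. \textbf{180} (2014).

\bibitem[Kos15]{kos} T.~Koshikawa, \emph{On heights of motives with semistable reduction}, preprint, 2015.

\bibitem[Laf02]{laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[LP92]{lp} M.~Larsen and R.~Pink, \emph{On $\ell$-independence of algebraic monodromy groups in compatible systems of representations}, Invent. Math. \textbf{107} (1992).

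\bibitem[Laz04]{laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry. II}, Springer, 2004.

\bibitem[MY26]{my} K.~Madapusi and A.~Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem[MR15]{mr} D.~McKinnon and M.~Roth, \emph{Seshadri constants, Diophantine approximation, and Roth's theorem for arbitrary varieties}, Invent. Math. \textbf{200} (2015).

\bibitem[Mil83]{milne} J.~S.~Milne, \emph{The action of an automorphism of $\CC$ on a Shimura variety and its special points}, Arithmetic and geometry I, Progr. Math. \textbf{35}, 1983.

\bibitem[Mum77]{mum} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem[Pat25]{pat} S.~Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on Shimura varieties, II}, arXiv:2504.00305.

\bibitem[Phi86]{phil} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986).

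\bibitem[PST21]{pst} J.~Pila, A.~N.~Shankar, and J.~Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H.~Esnault and M.~Groechenig, arXiv:2109.08788.

\bibitem[Pin98]{pink} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998).

\bibitem[RRS92]{rrs} R.~Richardson, G.~R\"ohrle, and R.~Steinberg, \emph{Parabolic subgroups with abelian unipotent radical}, Invent. Math. \textbf{110} (1992).

\bibitem[RC22]{rc} J.~E.~Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[SW20]{sw} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. \textbf{207}, 2020.

\bibitem[Ser68]{ser68} J.-P.~Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

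\bibitem[Ser81]{ser81} J.-P.~Serre, \emph{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, {\OE}uvres IV, no.~133.

\bibitem[Tem16]{temkin} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Simons Symposia, 2016.

\bibitem[Thu05]{thu} A.~Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.

\bibitem[UY12]{uy} E.~Ullmo and A.~Yafaev, \emph{Mumford--Tate and generalised Shafarevich conjectures}, arXiv:1209.0947.

\bibitem[Vas02]{vasiu} A.~Vasiu, \emph{Some cases of the Mumford--Tate conjecture and Shimura varieties}, arXiv:math/0212066.

\bibitem[Wal77]{wald} M.~Waldschmidt, \emph{Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables. II}, Lecture Notes in Math. \textbf{578}, 1977.

\bibitem[XY26]{xy} J.~Xie and Z.~Yang, \emph{Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302.

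\end{thebibliography}

\end{document}
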